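\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheoremstyle{plain2}{\topsep}{\topsep}{\itshape}{}{\bfseries}{.}{.5em}{\thmnumber{(#2)}\thmname{ #1}}
\theoremstyle{plain2}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Om{\Omega}
\def\rr{\langle r\rangle}\def\E{\mathcal E}\def\K{\mathcal K}\def\LL{\mathcal L}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}\def\nn{\mathbf n}

\begin{document}
\title{\sc Positive solutions for supercritical problems\\ in non-simply connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Dirichlet problem for
$$-\Delta u=u^p\quad\hbox{in }\Om$$
has infinitely many positive solutions in every smooth bounded domain of $\R^n$ which is not simply connected. Here $n$ is large and $\frac{n+2}{n-2}<p<\frac{n+1}{n-3}$, apart from a discrete set of exponents which depends only on $n$. By an example of Passaseo the upper bound on $p$ is sharp. The solutions are periodic entire solutions wrapped along a shortest noncontractible loop.
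\end{abstract}

\section{Introduction}
This paper is devoted to the problem
\begin{equation}\label{P}
-\Delta u=u^p,\quad u>0\quad\text{in }\Om,\qquad u=0\quad\text{on }\partial\Om,
\end{equation}
where $\Om\subset\R^n$ is a smooth bounded domain and $p$ exceeds $p_n=\frac{n+2}{n-2}$. A question of Rabinowitz, recorded in \cite{B}, asks whether a nontrivial topology of $\Om$ produces a solution, as it does for $p=p_n$. Passaseo \cite{Pa} found a solid torus with no solution for $p\ge p_{n-1}=\frac{n+1}{n-3}$, which left open the interval $(p_n,p_{n-1})$. Our main result concerns this whole interval.

\begin{teo}\label{main}
There is $n_0$ such that for each $n\ge n_0$ one can find a set $\mathcal D_n\subset(p_n,p_{n-1})$, without accumulation points in this interval, with the following property. If $p\in(p_n,p_{n-1})\setminus\mathcal D_n$ and $\Om$ is not simply connected, then \eqref{P} has infinitely many classical solutions.
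\end{teo}

No symmetry, smallness or nondegeneracy is required of $\Om$, and $p$ need not be close to a critical exponent. Together with the subcritical theory and \cite{BC,Pa}, this identifies the threshold for the effect of the first homology group.

\begin{coro}
Let $n\ge n_0$, $p>1$, $p\notin\mathcal D_n$. Problem \eqref{P} is solvable in every smooth bounded domain with $H_1(\Om;\Z_2)\ne0$ if and only if $p<\frac{n+1}{n-3}$.
\end{coro}

To describe the solutions, set $m=n-1$, $x=(t,y)\in\R\times\R^m$, $r=|y|$ and $\rr=1+r$. We call \emph{string} a positive solution $U$ of $-\Delta U=U^p$ in $\R^n$ which is even and $1$-periodic in $t$, radial in $y$, and satisfies
$$U\le C\rr^{2-m},\qquad U_t<0\ \text{ for }0<t<\tfrac12,\qquad U_r<0\ \text{ for }r>0.$$
Let $L=-\Delta-pU^{p-1}$. A \emph{Bloch solution of frequency} $\omega$ is a solution of $L\psi=0$ with $\psi(t+1,y)=e^{i\omega}\psi(t,y)$ and $\nabla\psi,\ \psi/\rr\in L^2((0,1)\times\R^m)$. A string is \emph{nondegenerate} if
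\begin{itemize}
\item[(a)] the Bloch solutions of frequency $0$ are spanned by the first derivatives of $U$;
\item[(b)] there are no nontrivial ones with $0<\omega\le\pi$, except possibly at a single $\omega_0<\pi$, where they are the multiples of a function $\Phi$, radial in $y$, with $J:=2\im\int\overline\Phi\Phi_t\,dy\ne0$.
\end{itemize}
Theorem \ref{main} is the combination of the next two results.

\begin{teo}\label{strings}
There are $n_0$ and $\mathcal D_n$ as above such that a nondegenerate string exists whenever $n\ge n_0$ and $p\in(p_n,p_{n-1})\setminus\mathcal D_n$.
\end{teo}

\begin{teo}\label{glue}
Let $n\ge50$ and assume that a nondegenerate string exists for the exponent $p$. If $\Om$ is not simply connected, then \eqref{P} has a sequence of solutions whose energies tend to infinity.
\end{teo}

Let us comment on the technique. The strings form a branch along which $p$ varies. Since the equation is supercritical, such a branch could blow up at any exponent. We exclude this by letting $n\to\infty$: the equation becomes $-\Delta v=v\log v^2$ in the plane, where the relevant solutions have separated variables. For Theorem \ref{glue} we wrap $k$ periods of a string along a loop and let $k\to\infty$. The energy is then a power of the length, and we minimize it over the shape of the loop while maximizing it over the parametrization. The function $\Phi$ causes a resonance, which we avoid, for all almost minimizing loops at once, by the choice of $k$.

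We point out three limits of the result. The dimension $n_0$ comes from a compactness argument and is not explicit. We do not know whether the exponents in $\mathcal D_n$ are true exceptions. Noncontractible domains which are simply connected are not covered.

We now recall some earlier work. For $p\ge p_n$ there is no solution in starshaped domains, by the Pohozaev identity, while there is always one in an annulus \cite{KW}. Bahri and Coron \cite{BC} solved \eqref{P} for $p=p_n$ whenever $\Om$ has nontrivial reduced $\Z_2$-homology. Above $p_n$, solutions were found in domains with small holes \cite{DFM,DW}, in thin tubes \cite{PPS} and in symmetric domains (see \cite{WY} and the survey \cite{CP}). Grossi and Noris \cite{GN} treated the ball, with a potential and $p$ large, by means of a constraint which turns out to be inactive. Their remark that general domains were not understood was our starting point, and we follow the same principle in Section \ref{s5}. The closest result is due to del Pino, Musso and Pacard \cite{DMP}. For $n\ge8$ and $p=p_{n-1}-\varepsilon$, with $\varepsilon$ small and nonresonant, they found a solution concentrating on a closed geodesic of $\partial\Om$, assumed nondegenerate and with negative inner normal curvature.

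Several ideas are borrowed. The bifurcation of periodic solutions from a lower dimensional one goes back to Dancer \cite{D}, for equations with a mass term (see also \cite{L}). The number of bubbles serves as a parameter in \cite{WY}. Resonance is handled by high order approximation in \cite{MM}. The large dimension limit is familiar from logarithmic Sobolev inequalities, see for instance \cite{DEFFL}.

Sections \ref{s2}--\ref{s5} contain the proof of Theorem \ref{glue}. In Section \ref{s2} we introduce the approximate solutions and two constraints. The constrained problem is solved in Section \ref{s3}, and the constraints are removed in Sections \ref{s4} and \ref{s5}. Section \ref{s6} proves Theorem \ref{strings}. The estimates for the approximate solutions are in the Appendix.

\section{Variational setting and notations}\label{s2}
Let
$$a=\frac2{p-1},\qquad\alpha=n-2-2a,\qquad\nu=(m-2)p-m.$$
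Then $p_n<p<p_m$ means $0<\alpha<1$, and for $n\ge50$ it implies $1.9<\nu<2$. Expanding a string in Fourier series in $t$, we see that $U_t$ decays exponentially in $r$ and that
\begin{equation}\label{asy}
U=Ar^{2-m}+A'r^{2-m-\nu}+O(r^{2-m-2\nu}),\quad A>0,\qquad|\nabla^jU|\le C\rr^{2-m-j}.
\end{equation}
Let $\E=\int_0^1\!\int(\frac12|\nabla U|^2-\frac1{p+1}U^{p+1})>0$ be the energy of a period.

\begin{lemma}\label{poh}
A string satisfies $\int_0^1\!\int|\nabla_yU|^2=m\E$, $\int_0^1\!\int U_t^2=(1-\alpha)\E$ and
\begin{equation}\label{ten}
\int\Big(\frac12|\nabla U|^2-U_t^2-\frac{U^{p+1}}{p+1}\Big)dy=\alpha\E\quad\text{for all }t.
\end{equation}
Moreover $0<\alpha<1$.
\end{lemma}
\begin{proof}
Testing the equation with $y\cdot\nabla_yU$ and $U$ gives the first two identities. Testing with $U_t$ shows that the integral in \eqref{ten} is constant, and its mean is $\alpha\E$. At $t=\frac12$ we have $U_t=0\le U_{tt}$, hence $\int|\nabla_yU|^2dy\ge\int U^{p+1}dy$ and $\alpha>0$.
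\end{proof}

Until the end of Section \ref{s5}, $U$ is a fixed nondegenerate string. If $\omega_0$ does not exist, whatever concerns it is to be omitted. We fix an integer $M$, large in terms of $U$, with $M\omega_0\notin2\pi\Z$, and let $k\in M\mathbb N$ tend to infinity. Constants, including those in $\lesssim$ and $\asymp$, may depend on $U,\Om,M$. We call \emph{negligible} a quantity which is $O(k^{-2n})$. The cutoff $\chi$ equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$.

\medskip\noindent\emph{The polygons.}
We scale $\Om$ so that the infimum of the lengths of its noncontractible loops is $1$, and work in $\Om_k=k\Om$. Let $d(x)=kd_1(x/k)$, where $d_1$ is smooth, positive in $\Om$ and equal to the distance from $\partial\Om$ near $\partial\Om$. Thus $|\nabla^jd|\lesssim k^{1-j}$. Set
$$D=k^{1/(m-1)},\qquad R=D^{1.1}.$$
In the Appendix we show that a flat boundary at distance $d$ raises the energy of a period by $w(d)+O(d^{2-m-2\nu})$, where $w(d)=c_0d^{2-m}+c_1d^{2-m-\nu}$ and $c_0>0$. Let $\rho(d)=1+w(d)/(\alpha\E)$ for large $d$. We extend $\rho$ to $(0,\infty)$ so that $1/\rho$ is increasing, proportional to $d$ near $0$, and has small first and second derivatives. Then the metric $\rho(d)^2dx^2$ on $\Om_k$ is complete, with injectivity radius larger than $2M$.

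This metric has a shortest noncontractible closed geodesic, of length $\Lambda$. Pushing a Euclidean shortest loop inwards by $D$ gives $k\le\Lambda\le k+CD$. The Euclidean curvature vector of a geodesic is the normal part of $\nabla\log\rho$. Looking at a minimum point of $d$ we deduce that
\begin{equation}\label{geo}
\text{closed geodesics have }d\gtrsim D\text{ and curvature }O(1/k).
\end{equation}

For a closed polygon $X=(x_j)$ with $k/M$ vertices in $\Om_k$ we set
$$d_j=d(x_j),\quad\tau_j=\frac{x_{j+1}-x_j}M,\quad\kappa_j=\tau_j-\tau_{j-1},\quad\ell_j=\frac{\operatorname{dist}_\rho(x_j,x_{j+1})}M,$$
$$\LL=M\sum\ell_j,\quad V=\sum(\ell_j-\LL/k)^2,\quad F_0=M\E\sum\ell_j^\alpha,\quad B=M\sum d_j^{2-m},$$
$$N=D^{-3}+\sum\big(|\kappa_j|^2+(|\tau_j|-1)^2+d_j^{2-m-2\nu}\big).$$
Sequences are measured in $\ell^2$. We regard $X$ as a broken geodesic and, for a small fixed $\varepsilon_0>0$, consider the compact sets
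\begin{gather*}
\mathcal B=\{X\text{ noncontractible}:\ \LL\le\Lambda+1,\ V\le\varepsilon_0\},\\
\K=\{X\in\mathcal B:\ N\le D^{-2.4},\ \LL\le\Lambda+3D^{-2}\}.
\end{gather*}
With $c_k=k\E(\Lambda/k)^\alpha$, Taylor's formula gives on $\mathcal B$
\begin{equation}\label{F0}
F_0=c_k+\theta_1(\LL-\Lambda)-\theta_2V,\qquad\theta_1,\theta_2\asymp1.
\end{equation}
On $\K$ the Euclidean length is at least $k$, so that
\begin{equation}\label{Bb}
B\lesssim D,\qquad\sum d_j^{2-m-\nu}\lesssim(BN)^{1/2}=o(1),\qquad d_j^{-m}\le D^{-2.3}.
\end{equation}

\medskip\noindent\emph{The coordinates.}
Let $\varphi$ be Meyer's scaling function. It is a real even Schwartz function with orthonormal integer translates, and $\hat\varphi$ is supported in $[-\frac{4\pi}3,\frac{4\pi}3]$ and equals $1$ near $0$. For $X\in\K$ put $\varphi_j(t)=\varphi(t/M-j)$ and
$$\gamma(t)=\sum_{j\in\Z}x_j\varphi_j(t),\qquad\lambda=|\gamma'|.$$
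Since this formula reproduces affine functions, $\gamma''$ and its derivatives are $O(\|\kappa\|)$, and $\lambda-1$ is $O(\sqrt N)$, both in $L^2(0,k)$ and in $L^\infty$. Moreover $|\gamma(t)-\gamma(t')|\gtrsim|t-t'|$ for $|t-t'|\le k/2$. For $|t-t'|\lesssim D$ this follows from the bound on $\gamma''$. Otherwise a shortcut would split $\gamma$ into two loops shorter than $k$, one of them noncontractible.

Let $e_0=\gamma'/\lambda$, let $e_1,\dots,e_m$ be a parallel normal frame, and write
$$x=\gamma(t)+\lambda\sum y_ie_i,\qquad\tilde u(t,y)=\lambda^au(x).$$
These are coordinates for $r\lesssim R$, with values in the flat cylinder $\mathcal C$ obtained by identifying $t=0$ and $t=k$ through the holonomy of the frame. Outside this tube $r$ denotes the distance from $\gamma$. Inside it, $d$ stands for $d(\gamma(t))$.

The spectrum of $\gamma$ lies in $[-5/M,5/M]$, so $|\gamma''|\lesssim D^{-0.2}$ for $|\im t|\le\frac M5\log D$. Hence $\lambda$, $e_i$ and the coefficients of the metric are bounded holomorphic functions there, and
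\begin{equation}\label{slow}
\text{their Fourier coefficients of frequency $\omega$ are }O(D^{-M|\omega|/5}).
\end{equation}
In an integral against such functions, a $1$-periodic factor can thus be replaced by its mean, with a negligible error. We decompose functions on $\mathcal C$ according to the eigenvalue $e^{i\omega}$, $|\omega|\le\pi$, of the translation $t\mapsto t+1$. A function is \emph{slow} if, up to a negligible error, it involves only frequencies $|\omega|\le C(n)/M$.

For $0<s\le m-2$ let $\mathcal N_s=\int_0^k(1+|x-\gamma|^2)^{-(s+1)/2}dt\asymp\rr^{-s}$. It is superharmonic, and $-\Delta\mathcal N_s\asymp\rr^{-s-2}$ if $s<m-2$. This gives Hardy's inequality $\|\phi/\rr\|_2\lesssim\|\phi\|:=\|\nabla\phi\|_2$ in $H^1_0(\Om_k)$, and also $\|\phi\nabla\log\mathcal N_{m-2}\|_2\le2\|\phi\|$. Multiplying $\Delta\phi$ by $\mathcal N_{m-2}^{2s/(m-2)}\phi$ we obtain
\begin{equation}\label{agm}
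\|\phi\|_{(s)}:=\big\|\rr^{-s}(|\nabla\phi|+|\phi|/\rr)\big\|_2\lesssim\|\rr^{1-s}\Delta\phi\|_2,\qquad|s|<\tfrac{m-2}2.
\end{equation}

\medskip\noindent\emph{The approximate solution.}
Let $g$ be nondecreasing, smooth on $(0,\infty)$, equal to $u_+^p$ for $u\le2\max U$ and affine for large $u$. Let $G$ be its primitive and $E(u)=\int_{\Om_k}\frac12|\nabla u|^2-G(u)$. Since $p>p_n$, $g'$ is H\"older continuous with exponent $\frac4{n-2}$, and so is $E''$ on $H^1_0(\Om_k)$, uniformly in $k$. Define
$$\tilde W=\chi(r/R)U,\qquad W^*(x)=W(x^*),\qquad W_0=W-W^*\in H^1_0(\Om_k),$$
where $x^*$ is the mirror image of $x$ in $\partial\Om_k$, and $W^*=0$ far from $\partial\Om_k$. The following lemma is proved in the Appendix.

\begin{lemma}\label{app}
Let $X\in\K$.

\noindent i) $-\Delta W_0-g(W_0)=\mathcal R_1+\mathcal R_2+\mathcal R_3$ with supports in $r\lesssim R$. Here $\mathcal R_1$ is the term of $-\Delta W$ which is linear in $\gamma'',\gamma'''$, $\|\mathcal R_2\|_{H^{-1}}=o(\|\kappa\|)$, and
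$$|\mathcal R_1|\lesssim(|\gamma''|+|\gamma'''|)\rr^{2-m},\qquad|\mathcal R_3|\lesssim\rr^{-2-\nu}(r+d)^{2-m}+R^{-m}.$$
In particular $\|E'(W_0)\|^2\lesssim N$.

\noindent ii) $E(W_0)=F_0(X)+O(N)$.

\noindent iii) If $q=O(\rr^{-m-\nu})$ is periodic and radial, then $\int qW^*=c(q)B+o(1)$.
\end{lemma}

\noindent\emph{The constraints.}
Let $Z_i$, $0\le i\le m$, be the multiple of $\chi(r)\partial_iU$ with $\int_0^1\!\int Z_i\partial_iU=1$, where $\partial_0=\partial_t$, and let $Z=\sum Z_ie_i$. Let $\mathcal A$ be the space of functions $b(t)$ with spectrum in $[-1/M,1/M]$ and $b(t+k)=e^{-ik\omega_0}b(t)$, with the $L^2$ norm. We impose
\begin{gather}
\mathfrak m_j(u,X):=\int\varphi_j(\tilde u-U)Z\,dt\,dy=0\quad\text{for all }j,\label{C1}\\
\int(\tilde u-U)\chi(r)\,b\,\Phi\,dt\,dy=0\quad\text{for all }b\in\mathcal A.\label{C2}
\end{gather}
The Lagrange multipliers $\mu_j\in\R^n$ and $\mu'\in\mathcal A$ act on a test function $\phi$ by $\int\mathcal M\tilde\phi\,dt\,dy$, where $\mathcal M=\sum\varphi_j\mu_j\cdot Z+\chi\re(\mu'\Phi)$.

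\section{Existence of the constrained critical points}\label{s3}
\begin{lemma}\label{lin}
For $X\in\K$, the equation $E''(W_0)\phi=f+\mathcal M$, with prescribed values of the linearized constraints, has a unique solution $(\phi,\mu,\mu')$, bounded by the data uniformly in $k$. The same holds for the flat problem, that is, for $L$ on $\mathcal C$ with constant $e_i$.
\end{lemma}
\begin{proof}
Consider first the flat problem. On each frequency $\omega$, $L$ becomes the identity minus a compact operator, and the symmetrized form of the latter depends continuously on $\omega$. It is invertible unless $\omega=0,\pm\omega_0$. Each frequency within $1/M$ of $\pm\omega_0$ carries one constraint, which does not vanish on $\Phi$. So the system is invertible at $\pm\omega_0$, and therefore at all these frequencies.

Constraint \eqref{C1} couples the frequencies $\omega_l=\omega+2\pi l/M$, with $|\omega|\le\pi/M$ and $|l|\le1$, and its $n$ components decouple by symmetry. At $\omega=0$ the system is invertible by (a). For $\omega\ne0$ it is invertible if
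\begin{equation}\label{Sig}
\Sigma_i(\omega):=\sum_l\hat\varphi(M\omega_l)^2G_i(\omega_l)\ne0,\qquad G_i(\omega)=\langle L^{-1}(e^{i\omega t}Z_i),e^{i\omega t}Z_i\rangle,
\end{equation}
the product being taken over one period. Now $G_i$ is real, even and continuous for small $\omega\ne0$, and $|G_i|\to\infty$ as $\omega\to0$. Thus it has a constant sign and \eqref{Sig} holds. The bounds are uniform by compactness.

In $\Om_k$ the system is symmetric, so it suffices to exclude normalized solutions whose data tend to zero. By Hardy's inequality there are radii $r_k\to\infty$, as slowly as we like, such that $\|\phi\nabla\chi(r/r_k)\|_2\to0$. Since $g'(W_0)\lesssim\rr^{-2-\nu}$, the function $(1-\chi(r/r_k))\phi$ tends to zero. The rest of $\phi$ solves the flat problem up to $o(1)$, with $\mu_j$ written in the frame $e_i(Mj)$. This is a contradiction.
\end{proof}

By Lemmas \ref{app}, \ref{lin} and the contraction principle, $E$ has a critical point $u^0=W_0+\phi$ under \eqref{C1}--\eqref{C2}, continuous in $X$, with
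\begin{equation}\label{u0}
\|\phi\|+\|\mu\|+\|\mu'\|\lesssim\sqrt N,\qquad E(u^0)=F_0(X)+O(N).
\end{equation}

\begin{lemma}\label{tiny}
The multiplier $\mu'$ is negligible, and $\psi=\tilde u^0-U$ is slow in $r\le\frac12\log^3k$.
\end{lemma}
\begin{proof}
In $r\le\log^3k$, elliptic estimates give $\|\psi\|_{C^2}\lesssim D^{-1.2}$, and the equation reads $L\psi=\mathcal F(\psi)+\mathcal M$. Here $\mathcal F$ collects the perturbation of the metric and the nonlinear remainder. It is analytic in $\psi/U$ and linear in the derivatives of $\psi$, its coefficients are slow by \eqref{slow}, and its Lipschitz constant from $H^2$ to $L^2$ is at most $D^{-1}$.

Let $K=K(n)$ be large. Let $\Pi_i$ be a smooth frequency cutoff, equal to $1$ for $|\omega|\le K^i/M$ and to $0$ for $|\omega|\ge2K^i/M$. It is bounded in $C^2$ and commutes with $L$. Let $\epsilon_i$ be the $H^2$ norm of $(1-\Pi_i)\psi$ in $r\le\log^3k-i\log^2k$. We have $\mathcal F(\psi)=\mathcal F(\Pi_i\psi)+O(D^{-1}\epsilon_i)$. Frequencies add under products. Hence, by Taylor's formula, $1-\Pi_{i+1}$ annihilates $\mathcal F(\Pi_i\psi)$ up to $O(k^{-3n})$, as well as the terms of $\mathcal M$ containing $\mu_j$. For $M$ large it affects neither $\mu'$ nor \eqref{C2}.

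On the frequencies $|\omega|\ge1/M$ we have $-\Delta\ge M^{-2}$. There the inverse of $L$ under \eqref{C2} remains bounded with weights $e^{\pm\varepsilon r}$, $\varepsilon$ small. Cutting off in $r$ therefore costs only $k^Ce^{-\varepsilon\log^2k}$ in the smaller tube, and
$$\epsilon_{i+1}+\|\mu'\|\lesssim D^{-1}\epsilon_i+k^{-3n}.$$
The conclusion follows after $3n^2$ steps.
\end{proof}

\section{Removal of the resonant constraint}\label{s4}
The boundary shifts the phase of $\Phi$ by a multiple of $B$, which may be large. We first show that this shift is essentially the same for all $X\in\K$.

\begin{lemma}\label{sel}
Given $c_*\in\R$, there are $c>0$ and infinitely many $k\in M\mathbb N$ such that
\begin{equation}\label{nr}
\operatorname{dist}\big(k\omega_0+c_*B(X),2\pi\Z\big)\ge c\quad\text{for all }X\in\K.
\end{equation}
\end{lemma}
\begin{proof}
Fix a large $k_0$. For a noncontractible loop $\Gamma\subset\Om$ and $0\le s\le1$, set $\LL_s(\Gamma)=k_0\int_\Gamma\rho(k_0e^sd_1)$ and $\Lambda(s)=\min\LL_s$. We have $|d\rho'|+|d^2\rho''|\lesssim\rho-1$. So if $\Gamma$ is within $1$ of the minimum for some $s$, the first two derivatives of $s\mapsto\LL_s(\Gamma)$ are $O(D)$. In particular $\Lambda(s)$ has Lipschitz constant $O(D)$. Summing its second differences of step $h=D^{-3/2}$, we find $s_0$ with
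$$\Lambda(s_0+h)+\Lambda(s_0-h)-2\Lambda(s_0)\ge-CD^{-2}.$$
If $\LL_{s_0}(\Gamma)\le\Lambda(s_0)+CD^{-2}$, then $\Lambda(s_0\pm h)\le\Lambda(s_0)\pm h\,\partial_s\LL_{s_0}(\Gamma)+CD^{-2}$. Hence $\partial_s\LL_{s_0}(\Gamma)$ is independent of $\Gamma$ up to $O(D^{-1/2})$.

Let $k,k+M$ be the multiples of $M$ closest to $k_0e^{s_0}$. For both values, the rescaled polygons of $\K$ are such loops $\Gamma$. By \eqref{Bb} and \eqref{tilt} below,
$$e^{s_0}\partial_s\LL_{s_0}(\Gamma)=(2-m)\frac{c_0}{\alpha\E}B+o(1).$$
Thus $B$ is constant up to $o(1)$ on the union of the two sets $\K$. Since $M\omega_0\notin2\pi\Z$, either $k$ or $k+M$ satisfies \eqref{nr}.
\end{proof}

\begin{prop}\label{res}
There is $c_*$ such that, if \eqref{nr} holds and $k$ is large, then for each $X\in\K$ the functional $E$ has a critical point $u_X$ under \eqref{C1} alone. It is of class $C^1$ in $X$, and $\|u_X-u^0\|\le k^{-n}$.
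\end{prop}
\begin{proof}
Let $\mathcal Q=E''(u^0)$. Let $\mathcal H$ be the tangent space to \eqref{C1}, and $\mathcal H_0$ the tangent space to both constraints. It suffices to show that the inverse of $\mathcal Q$ on $\mathcal H$ is $O(k^2)$. Indeed, Lemma \ref{tiny} and the H\"older continuity of $E''$ then allow us to apply the contraction principle in a ball of radius $k^{3-2n}$.

\emph{Step 1.} Normalize $\int_0^1\!\int\chi|\Phi|^2=1$. For $|\xi|\le1/M$, the flat system gives $\Phi_\xi$, of frequency $\omega_0+\xi$, and a real $\Theta(\xi)$ with
$$L\Phi_\xi=\Theta(\xi)e^{i\xi t}\chi\Phi,\qquad\langle\Phi_\xi,e^{i\xi t}\chi\Phi\rangle=1.$$
They are analytic in $\xi$ and independent of $M$, $\Phi_\xi$ decays exponentially in $r$, and $\Theta(\xi)=J\xi+O(\xi^2)$. For $b=\sum b_\xi e^{i\xi t}\in\mathcal A$ let
$$\tilde\Psi_b=\re\sum b_\xi\Phi_\xi=\re(b\Phi)+O(\|b'\|_2),$$
cut off at $r=\frac14\log^3k$. After a negligible correction, these functions form a complement of $\mathcal H_0$ in $\mathcal H$. They are orthogonal to $\mathcal H_0$ for the quadratic form $Q$ of $L$, again up to a negligible error.

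By Lemma \ref{lin}, $\mathcal Q$ is uniformly invertible on $\mathcal H_0$. Let $\mathcal Q'$ be its Schur complement, a form on $\mathcal A$. With an exponential weight, the coefficients of $\mathcal Q-Q$ are $O(\sqrt N)$ in $L^2\cap L^\infty$. They are slow, so the terms containing $\Phi^2$ are negligible, because $2\omega_0\notin2\pi\Z$. Writing $|b|_*=\|b\|_\infty+\|b'\|_2$ we obtain
\begin{equation}\label{eff}
2\mathcal Q'(b,b_1)=\re\int_0^k\big(\Theta(-i\partial_t)b+\beta b\big)\overline{b_1}\,dt+o(|b|_*|b_1|_*).
\end{equation}
Here $\beta(t)\in\R$ is the integral in $y$ of the density of $(\mathcal Q-Q)(\Phi,\overline\Phi)$, and $\|\beta\|_2=o(1)$.

\emph{Step 2: $\int\beta=-Jc_*B+o(1)$ for a constant $c_*$.} The terms of $\beta$ which are quadratic in $\lambda-1,\gamma'',\psi$ contribute $O(N)$. The term linear in the normal part of $\gamma''$ is odd in $y$. The term linear in $\lambda'$ is negligible because $\int\lambda'=0$, and the one linear in $\lambda-1$ because $Q(\Phi,\overline\Phi)$ vanishes on each period. There remains $-\int q\psi$, with $q=p(p-1)U^{p-2}|\Phi|^2$.

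The function $q$ is even in $t$, since $\overline{\Phi(-t,y)}$ is a multiple of $\Phi$. By (a) there is an even, periodic, radial $\zeta=O(\rr^{2-m})$ with $L\zeta=q$. Construct $\zeta_0\in H^1_0(\Om_k)$ from $\zeta$ as $W_0$ from $U$. As in Lemma \ref{app}, $-\Delta\zeta_0=q+pU^{p-1}\zeta+O(\sqrt N)$ in $H^{-1}$.

We test the equation for $u^0$ with $\zeta_0$. The multipliers, and the terms of $\Delta W+g(W)$ linear in $\gamma'',\gamma'''$, contribute $O(N)$: against $\zeta$ they cancel by parity or integrate to zero. The term $\Delta W^*$ contributes $O(N+\int d^{2-m-\nu})$. So does the nonlinear remainder, which is $O(U^{p-2}\psi^2)$, because $\int U^{p-1}\psi^2\lesssim N+\int d^{2-m-\nu}$. By \eqref{Bb},
$$\int\phi\,(q+pU^{p-1}\zeta)=\int pU^{p-1}(\phi-W^*)\zeta+o(1).$$
Thus $\int q\psi=\int W^*\Delta\zeta+o(1)$, and Lemma \ref{app} iii) applies.

\emph{Step 3.} If the inverse of $\mathcal Q'$ is not $O(k^2)$, there is $b$ with $\|b\|_\infty=|b(t_0)|=1$ and $|\mathcal Q'(b,b_1)|\le k^{-3/2}\|b_1\|_2$ for all $b_1$. Taking $b_1=-iJb'$ in \eqref{eff} gives $\|b'\|_2=o(1)$. By Step 2 and \eqref{nr}, the problem
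$$-iJb_0'+\beta b_0=b(t_0)\delta_{t_0},\qquad b_0(t+k)=e^{-ik\omega_0}b_0(t)$$
has a uniformly bounded solution. Let $b_1\in\mathcal A$ be a smooth frequency truncation of $b_0$. Since $b_0'$ is a Dirac mass plus a function bounded in $L^2$, we have $|b_1|_*+\|b_1-b_0\|_2\lesssim1$. Then \eqref{eff} gives $2\mathcal Q'(b,b_1)=1+o(1)$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{glue}}\label{s5}
From now on $k$ satisfies \eqref{nr}. We write $u=u_X=W_0+\phi$, denote by $\mu$ its multipliers, and set $F(X)=E(u_X)$. By \eqref{u0},
\begin{equation}\label{FF0}
|F-F_0|\lesssim N\quad\text{on }\K.
\end{equation}

\begin{lemma}\label{pt}
We have $0<u\lesssim\rr^{2-m}$, $|\nabla u|\lesssim\rr^{1-m}$ and $g(u)=u^p$. If $d=d(\gamma(t))\le D^2$, then $|\nabla u|\gtrsim d^{1-m}$ on $\partial\Om_k\cap B_{2d}(\gamma(t))$.
\end{lemma}
\begin{proof}
For bounded $r$ we have $\tilde u-U\to0$ uniformly. Thus $-\Delta u\ge0$, with $-\Delta u\gtrsim1$ for $r\le2$. For large $r$, $u$ is small in $L^{2n/(n-2)}(B_{r/2}(x))$ and $-\Delta u\lesssim u^{p_n}$. By $\varepsilon$-regularity, $r^2g(u)/u$ is small there. Comparison with $\mathcal N_s$, for $s$ close to $m-2$, gives $g(u)\lesssim\rr^{-m-1}$. The upper bounds follow from the representation formula and gradient estimates. They also give $u\le2\max U$. Finally $u\gtrsim d^{2-m}$ in $B_{d/2}(\gamma(t))$, and we apply the Harnack inequality and Hopf's lemma at scale $d$.
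\end{proof}

Set $\vartheta=\|(d_j^{2-m})\|+k^{-1/2}$ and $\nn_j=\nabla d(x_j)$.

\begin{lemma}\label{grad}
Let $X\in\K$.

\noindent i) $\nabla F=-M\mu+o(\|\mu\|)$.

\noindent ii) $\nabla F=-\mathbf A\kappa+o(\|\kappa\|)+O(\vartheta)$. In the frames $e_i(Mj)$, the operator $\mathbf A$ acts on the $i$-th component as a convolution with a fixed continuous symbol $A_i$, where $A_0<0$ and $A_1=\dots=A_m>0$.

\noindent iii) If $R\le R'\le D^2$ and $R'\|\kappa\|=o(1)$, then
\begin{equation}\label{force}
\partial_{x_j}F=S_{j-1}-S_j-P_j\nn_j+\epsilon_j,\qquad S_j=T(|\tau_j|)\frac{\tau_j}{|\tau_j|}+\delta_j,
\end{equation}
with $T(s)=\alpha\E s^{\alpha-1}$, $P_j\asymp d_j^{1-m}$, $\|\delta\|\lesssim\|\kappa\|+\vartheta$ and $|\epsilon_j|\lesssim R'^{1-m}+P_jR'/k$.

\noindent Statements ii) and iii) hold for $F_0$ too.
\end{lemma}
\begin{proof}
i) Differentiating $\mathfrak m(u_X,X)=0$ gives $dF=-\sum\mu_j\cdot\partial_X\mathfrak m_j$. For a straight string $\partial_X\mathfrak m=M\operatorname{Id}$, by the orthogonality of the $\varphi_j$, since the variations of $\lambda$ and $e_i$ drop out by parity. In general the error is $o(1)$.

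ii) The function $\phi$ solves $-\Delta\phi-q\phi=\mathcal M-\mathcal R_1-\mathcal R_2-\mathcal R_3$, where $q=O(\rr^{-2-\nu})$ is a difference quotient of $g$. The values of its constraints are $O(\vartheta)$, and the operator is $E''(W_0)+o(1)$. Let $s=\frac{m-4}2$, so that $\|\rr^{1-s}\mathcal R_3\|_2\lesssim\vartheta$. By \eqref{agm}, each application of $(-\Delta)^{-1}q$ lowers the index $s$ by $\nu$. After subtracting finitely many terms of the Neumann series we can use Lemma \ref{lin}, and get
\begin{equation}\label{wt}
\|\phi\|_{(s)}+\|\mu\|\lesssim\|\kappa\|+\vartheta.
\end{equation}
Localizing as in that lemma, we also see that $\mu$ differs by $o(\|\kappa\|)+O(\vartheta)$ from the multiplier of the flat problem with source $-\mathcal R_1$. This gives ii), with continuous symbols.

For $\omega\ne0$, $\mathcal R_1$ is $L$ applied to the variation of $W$. This yields $A_i(\omega)^{-1}=4M^{-2}\sin^2(M\omega/2)\Sigma_i(\omega)$, so $A_i$ is real and nonzero. For $\omega=0$, $\gamma''$ has constant components $(\sigma_0,\sigma)\in\R\times\R^m$, and
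$$\mathcal R_1=\sigma_0(2y\cdot\nabla_y+2a+1)U_t+\sigma\cdot\nabla_yU-2(\sigma\cdot y)U_{tt}.$$
Testing with $\partial_iU$ and using Lemma \ref{poh}, we find $A_0(0)=-\alpha(1-\alpha)\E$ and $A_i(0)=\alpha\E$ for $i\ge1$. The signs follow by continuity.

iii) Given a variation $\dot X$, let $Y$ be $\chi(r/R')$ times the piecewise linear function of $t$ with values $\dot x_j$ at $t=Mj$. Let $\mathcal T=(\frac12|\nabla u|^2-G(u))I-\nabla u\otimes\nabla u$. Testing the equation with $Y\cdot\nabla u$ gives
$$-\sum\mu_j\cdot\partial_u\mathfrak m_j[Y\cdot\nabla u]=\int_{\Om_k}\mathcal T:\nabla Y-\frac12\int_{\partial\Om_k}|\nabla u|^2\,Y\cdot\nabla d.$$
The operator $\dot X\mapsto\partial_u\mathfrak m[Y\cdot\nabla u]-\partial_X\mathfrak m[\dot X]$ has a rapidly decaying matrix. It vanishes on constants, because $\mathfrak m$ is invariant under simultaneous translations of $u$ and $X$. So the left hand side is $dF[\dot X]+O(\|\mu\|\,\|(\dot x_{j+1}-\dot x_j)\|)$, and this error goes into $\delta$.

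The $t$-derivative of $Y$ produces $\sum S_j\cdot(\dot x_{j+1}-\dot x_j)$, whose main term is computed by \eqref{ten}. The error on a section is bounded by the curvature terms plus $d^{2-m}+R^{2-m}+\int(|\nabla\phi|+|\phi|/\rr)\rr^{1-m}dy$. By \eqref{wt} it has the stated norm. The derivative of the cutoff goes into $\epsilon_j$.

Since $d\circ\gamma>0$, we have $|d'|^2\lesssim R'(\|\kappa\|+1/k)=o(1)$ where $d\lesssim R'$. So $\partial\Om_k$ is transversal to the sections. By Lemma \ref{pt}, the boundary integral gives $P_j\nn_j+O(P_jR'/k)$, with $P_j\lesssim d_j^{1-m}$. The opposite bound holds if $d_j\le R'/4$, and otherwise it can be arranged by changing $\epsilon_j$.

For $F_0$ it is enough to use the first variation of the distance, and the fact that along a geodesic $\rho$ times the unit tangent has derivative $\rho'\nabla d$.
\end{proof}

Choose a smooth $0\le\chi_1\le1$ with $\chi_1(N)=1$ for $N\le D^{-2.7}$, $\chi_1(N)=0$ for $N\ge D^{-2.5}$ and $|N\chi_1'|\lesssim1/\log D$. Define on $\mathcal B$
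$$\tilde F=F_0+\chi_1(N)\,\chi\big(D^2(\LL-\Lambda)\big)(F-F_0).$$
By \eqref{FF0}, $|\tilde F-F_0|\le\varepsilon:=CD^{-2.5}$. Note that $V\lesssim N$ whenever $N\le D^{-2.4}$.

\begin{lemma}\label{link}
$\tilde F$ has a critical point with $N\le D^{-2.4}$ and $\LL-\Lambda\lesssim D^{-2.4}$.
\end{lemma}
\begin{proof}
Given $X\in\mathcal B$, slide the vertices along the broken geodesic so that the length of the $j$-th arc varies at the rate $M(\ell_j-\LL/k)$. By the triangle inequality $\dot\ell_j=\ell_j-\LL/k-s_j$ with $s_j\ge0$. Since $\alpha<1$,
\begin{equation}\label{slide}
\dot F_0\le-c\Big(V+\sum s_j\Big),\qquad|\dot V|\le2\Big(V+\sum s_j\Big).
\end{equation}

Suppose that there is no critical point in $\{|\tilde F-c_k|\le3\varepsilon\}$. In this strip $\LL<\Lambda+1$ by \eqref{F0}. By \eqref{slide} and a partition of unity, there is a vector field on it along which $\tilde F$ decreases at unit speed, with $|\dot V|\le C$ where $V\ge\varepsilon_0/2$.

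Consider the polygons of $\mathcal B$ inscribed in a shortest geodesic, with $x_0$ fixed. They form a ball with coordinates $\ell_j-\LL/k$, on which $\tilde F\le c_k+\varepsilon-cV$. Let each point flow until $\tilde F\le c_k-2\varepsilon$. This takes a time at most $3\varepsilon$, and only points with $V\lesssim\varepsilon$ move. So the boundary stays fixed and nothing leaves $\mathcal B$. By the Brouwer degree the new ball contains a polygon with $V=0$. There $\tilde F\ge c_k-\varepsilon$, a contradiction.

So there is a critical point in the strip. If $N>D^{-2.4}$, it is critical for $F_0$. Then $V=0$ by \eqref{slide}, and the polygon is a closed geodesic. Now \eqref{geo} gives $N\lesssim D^{1-2\nu}\le D^{-2.8}$, a contradiction. The bound on $\LL$ follows from \eqref{F0}.
\end{proof}

It remains to see that the cutoff $\chi_1$ is inactive.

\begin{prop}\label{inactive}
At this critical point $N\lesssim D^{-2.8}$.
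\end{prop}
\begin{proof}
We have $\chi_1\nabla F+(1-\chi_1)\nabla F_0+o(1)\nabla N=0$. Lemma \ref{grad} ii) gives $\|\kappa\|\lesssim\vartheta$. The three terms of $o(1)\nabla N$ can be absorbed in $\delta$, $T$ and $P$ respectively. Thus
\begin{equation}\label{bal}
S_j-S_{j-1}=-P_j\nn_j+\epsilon_j
\end{equation}
with the bounds of Lemma \ref{grad} iii), where $T\asymp1$ and $-T'\asymp1$ near $1$. Moreover
\begin{equation}\label{pi}
\pi_j:=S_j\cdot\nn_j=\frac{T(|\tau_j|)}{M|\tau_j|}(d_{j+1}-d_j)+O(|\delta_j|+1/k).
\end{equation}

\emph{Step 1.} Take $R'=R$ and $\eta_j=d_j^{1-m}$. Multiply \eqref{bal} by $\eta_j\nn_j$ and sum by parts. The product $(\eta_{j+1}-\eta_j)(d_{j+1}-d_j)$ is comparable to $-d_j^{-m}(d_{j+1}-d_j)^2$. So \eqref{pi}, Young's inequality and \eqref{Bb} give
$$\|\eta\|^2\lesssim\sum d_j^{-m}|\delta_j|^2+1/k\lesssim D^{-2.3}\vartheta^2+1/k.$$
Since $d_j^{2-m}\le D(\eta_j+1/k)$, we have $\vartheta^2\lesssim D^2(\|\eta\|^2+1/k)$. Hence
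\begin{equation}\label{st1}
\|\eta\|^2\lesssim1/k,\qquad\|\kappa\|+\|\delta\|\lesssim Dk^{-1/2},\qquad\sum d_j^{2-m-2\nu}\lesssim D^{1-2\nu}.
\end{equation}
For the last bound we separate $d_j\le D$ from $d_j>D$.

\emph{Step 2.} Now we may take $R'=D^2$, so that $\sum|\epsilon_j|\lesssim D^2/k$, while $\sum(|\delta_j|+|\kappa_j|)\lesssim D$. We claim that the oscillation of $|S_j|^2$ is $O(D^2k^{-2/3})$.

By \eqref{bal}, $\pi_{j+1}-\pi_j\le C/k$. Let $d_i\le D^2$. Sum \eqref{pi} over $ck|\pi_i|$ indices, forwards if $\pi_i<0$ and backwards otherwise. As $d$ stays positive, we find $\pi_i^2\lesssim D^2/k$.

Suppose that also $d_{i'}\le D^2$, with $i<i'\le i+k^{2/3}$. For $i\le j\le i'$ we have $\pi_j\le Ck^{-1/3}$, hence $d_j\lesssim k^{1/3}$ and $|\nn_j|=1$. The force $P_j\nn_j$ does not change the part of $S_j$ orthogonal to $\nn_j$. Therefore $I_j=|S_j|^2-\pi_j^2$ satisfies
$$I_{j+1}-I_j=-H_j(d_{j+1}-d_j)+O\big(|\delta_j|/k+k^{-2}+|\epsilon_{j+1}|\big),$$
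where $H_j=2T(|\tau_j|)^2|\tau_j|^{-2}\nabla^2d(x_j)(\tau_j,\tau_j)$. We have $|H_j|\lesssim1/k$, and the total variation of $H$ is $O(D/k)$. Summation by parts gives
$$\big||S_{i'}|^2-|S_i|^2\big|\lesssim\frac{D^2}k+\sum_{i\le j<i'}\Big(k^{1/3}|H_{j+1}-H_j|+\frac{|\delta_j|}k+k^{-2}+|\epsilon_{j+1}|\Big).$$
Cut the indices into $O(k^{1/3})$ intervals of length $k^{2/3}$, with common endpoints. In each of them apply this estimate between the first and the last index with $d_j\le D^2$. At all the other steps $P_j\lesssim k^{-2}$. The claim follows.

Since $-T'\asymp1$ and the mean of $|\tau_j|$ is $1+O(D/k)$, we get $\sum(|\tau_j|-1)^2\lesssim D^4k^{-1/3}\le D^{-3}$. Together with \eqref{st1}, this ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{glue}]
By Lemma \ref{link} and Proposition \ref{inactive}, $\tilde F=F$ near the critical point. By Lemma \ref{grad} i) the multipliers vanish. By Lemma \ref{pt}, $k^au(kx)$ solves \eqref{P}. Its energy is $(\E+o(1))k^{1-\alpha}$, which tends to infinity along the values of $k$ given by Lemma \ref{sel}.
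\end{proof}

\section{Proof of Theorem \ref{strings}}\label{s6}
Given a string, define $v(z,s)$ by
$$U=\big(a(m-2-a)\big)^{a/2}r^{-a}v,\qquad r=r_0e^{\iota z},\qquad t=\iota r_0s,\qquad\iota=(m-2-a)^{-1/2}.$$
We choose $r_0$ so that $v$ attains its maximum at $(0,0)$. The half period becomes $h=1/(2\iota r_0)$, and
\begin{equation}\label{EF}
-v_{zz}+\iota(1-\alpha)v_z-e^{2\iota z}v_{ss}=f(v):=a(v^p-v).
\end{equation}
In particular $\max v\ge1$. As $n\to\infty$ we have $\iota\to0$, $a\iota\to\infty$ and $f(v)\to v\log v^2$. We say that $U$ is \emph{simple} if $\max v<3$ and the set $\{z:v(z,0)\ge e^{-2}\}$ has diameter less than $6$. A limit of simple strings satisfies
\begin{equation}\label{cl}
v\le3,\qquad v\le e^{-2}\ \text{ for }|z|\ge6.
\end{equation}

In this section $Q(\psi)=\int|\nabla\psi|^2-pU^{p-1}\psi^2$ is taken over the half cell $0<t<\frac12$, on real radial functions of finite energy, with no boundary conditions. Let
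$$\mathcal V=\Big\{\psi:\ \int U_{tt}\psi\,dy=0\text{ at }t=0\text{ and at }t=\tfrac12\Big\}.$$
Note that $U_t\in\mathcal V$ and $Q(U_t,\cdot)=0$ on $\mathcal V$.

\begin{lemma}\label{lim}
There are $n_0,h_0$ such that, for $n\ge n_0$, a string satisfying \eqref{cl} has the following properties.

\noindent i) It is simple and $h\ge1/h_0$. If $h\ge h_0$, then $v<e^{-2}$ for $3\le s\le h$.

\noindent ii) $Q$ is not negative definite on any two-dimensional subspace of $\mathcal V$.

\noindent iii) $Q(\psi)>0$ if $\psi\in\mathcal V\setminus\R U_t$ vanishes at $t=0$.

\noindent iv) If $\psi\not\equiv0$ is a real, even, radial Bloch solution of frequency $0$, then $\int\psi\,U^p\log U\ne0$.
\end{lemma}
\begin{proof}
We consider a sequence of such strings with $n\to\infty$, and pass to subsequences freely. Where $v\le e^{-2}$ we have $f(v)\le-3v$ and $f'(v)\le-1$. Hence $v\le Ce^{-3|z|/2}$. Up to a positive factor, $Q$ becomes
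$$\int\big(\psi_z^2+e^{2\iota z}\psi_s^2-f'(v)\psi^2\big)e^{-\iota(1-\alpha)z}dz\,ds.$$
Since $v_s<0$, it is nonnegative under Dirichlet conditions and vanishes at $v_s$. By Poincar\'e's inequality in $s$, $h$ is then bounded below. Let $h\to h_\infty\le\infty$.

In $C^2_{loc}$, $v$ tends to a nontrivial solution of $-\Delta v=v\log v^2$ in $\R^2$. It is positive by V\'azquez's strong maximum principle. The bounded function $v_z+zv$ solves $-\Delta\psi=\psi\log v^2$, as $v$ does. A Liouville theorem of \cite{BCN} states that $w$ is constant if $\operatorname{div}(v^2\nabla w)=0$ in $\R^2$ and $vw$ is bounded. So $v_z/v+z$ is constant, and it vanishes at the origin. Therefore
$$v=e^{-z^2/2}\theta(s),\qquad\theta'^2=2\theta^2(1-\log\theta)-c,$$
where $c\ge0$ because $\theta>0$ on $\R$. Thus $\theta\le e$. If $h_\infty=\infty$, then $\theta$ is monotone on $(0,\infty)$. It is not the constant $\sqrt e$, which is unstable in a half-plane, so $\theta=e^{1-s^2/2}$. This proves i).

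Now let $\psi_n\in\mathcal V$ be normalized in the weighted $L^2$ space, with $Q(\psi_n)\le0$. The potential $-f'(v)$ is bounded below, and is arbitrarily large outside a compact set when $n$ is large. So $\psi_n$ converges, strongly in $L^2$ and weakly in $H^1_{loc}$, to some $\psi\ne0$ at which the limit form is nonpositive. On the $j$-th Hermite function of $z$ the limit operator is
$$L_j=-\partial_s^2-\log\theta^2-1+2j,\qquad j\ge0.$$
Since $L_1\theta=0$, the form of $L_1$ is nonnegative with kernel $\R\theta$, and those with $j\ge2$ are positive.

In particular the normalized functions $v_s$ converge to $\xi=e^{-z^2/2}\xi_0(s)$, where $\xi_0\le0$ solves $L_0\xi_0=0$ with Dirichlet conditions. So $L_0\ge0$ under these conditions, with kernel $\R\xi_0$. This convergence is strong in energy, since both forms vanish. Hence the conditions defining $\mathcal V$, which say that $Q(v_s,\zeta(s)\psi_n)=0$ for all smooth $\zeta$, pass to the limit. They force the component $j=0$ of $\psi$ to vanish at $0$, and at $h_\infty$ if this is finite. We conclude that
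$$\psi\in\operatorname{span}\{\xi,\ zv\}.$$

If ii) failed, then adding $U_t$ we would find three orthonormal limits in this plane. If iii) failed, the whole plane would vanish at $s=0$. Both are impossible.

Let $\psi$ be as in iv). Green's formula with $x\cdot\nabla U+aU$ and with $U_t$, which solve the linearized equation, shows that $\psi\in\mathcal V$. By the Neumann condition at $s=0$, its limit is a nonzero multiple of $zv$. Testing with $U$ gives $\int\psi U^p=0$. So the failure of iv) means
$$\int\psi\,v^p\Big(z-\frac{\log v}{a\iota}\Big)e^{-\iota(1-\alpha)z}dz\,ds=0.$$
Testing \eqref{EF} with $\cosh z$ bounds $\int v\cosh z$ on the half cell, so we can pass to the limit. We get $\int z^2v^2=0$, a contradiction.
\end{proof}

From now on $n\ge\max(n_0,50)$ is fixed. Let $\mathcal X$ be the space of continuous, even, periodic, radial functions with the norm $\sup\rr^{m-2}|U|$. For $p$ near $[p_n,p_m]$, the map $(U,p)\mapsto U-(-\Delta)^{-1}U^p$ is analytic where $\inf\rr^{m-2}U>0$. Its derivative in $U$ is the identity minus a compact operator.

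\begin{prop}\label{branch}
There is an analytic arc $\Gamma\cong\R$ of pairs $(U,p)$, with $U$ a simple string, along which $p\to p_m$ at one end and $p\to p_n$ at the other.
\end{prop}
\begin{proof}
For a solution depending on $t$, $U_t$ has a sign in the half cell exactly when $1$ is the largest Dirichlet eigenvalue of $(-\Delta)^{-1}pU^{p-1}$ there. The largest eigenvalue is simple and isolated, so this condition is both open and closed. The same applies to $U_{y_1}$ in $\{y_1>0\}$. Hence the set $\mathcal S$ of simple strings is open in the set of solutions. By Lemma \ref{lim} iv), the map $(\dot U,\dot p)\mapsto L\dot U-\dot p\,U^p\log U$ is onto. So $\mathcal S$ is an analytic manifold of dimension one.

Let $U_\lambda(y)=\lambda^{(m-2)/2}U_1(\lambda y)$ be the Aubin--Talenti solutions in $\R^m$, for $p=p_m$. We normalize them so that the only negative eigenvalue of the linearized operator at $U_1$ is $-4\pi^2$, with eigenfunction $\psi_1>0$. At $U_1$ the kernel of $L$ in $\mathcal X$ is spanned by $\partial_\lambda U_\lambda$ and $\psi_1\cos2\pi t$. Moreover
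$$\int\partial_\lambda U_\lambda|_{\lambda=1}\,U_1^p\log U_1=\frac{m-2}{2(p+1)}\int U_1^{p+1}\ne0.$$
Write $U=U_\lambda+w$, with $w$ in a complement of $\partial_\lambda U_\lambda$. In the unknown $(w,p)$ the kernel is one-dimensional, and the eigenvalue $4\pi^2(1-\lambda^2)$ crosses zero transversally. By the theorem on bifurcation from a simple eigenvalue \cite{CR}, the solutions near $(U_1,p_m)$ which depend on $t$ form one curve, with $w=\varepsilon\psi_1\cos2\pi t+o(\varepsilon)$. They are strings exactly for $\varepsilon>0$. They are simple for $n$ large, because for $U_1$ we have $v=(\frac{p+1}2)^{a/2}\cosh^{-a}(\iota z)\to e^{(1-z^2)/2}$.

Let $\Gamma$ be the component of $\mathcal S$ containing these strings. It is an arc with one end at $(U_1,p_m)\notin\mathcal S$, and $p_n<p<p_m$ on it by Lemma \ref{poh}. Rescale a string of $\Gamma$ so that $r_0=1$. Since $U_{tt}(0,\cdot)\le0$, the function $U(0,\cdot)$ is a subsolution of a radial linear equation with potential $O(r^{-2}\min(r,1/r)^c)$, $c>0$. Hence $U\le C\rr^{2-m}$ uniformly.

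So a sequence in $\Gamma$ with $h$ bounded has a nontrivial limit point in $\mathcal X$. If this limit depends on $t$, it is a string satisfying \eqref{cl}, and it belongs to $\Gamma$ by Lemma \ref{lim} i). Otherwise $\alpha=1$ by Lemma \ref{poh}, and the limit is some $U_\lambda$. The condition on the Dirichlet eigenvalue gives $\lambda=1$, so the sequence lies on the first end.

Therefore $h\to\infty$ along the second end. There the rescaled strings subconverge to a bounded positive solution in $\R^n$. By Lemma \ref{lim} i), it satisfies $pU^{p-1}\le(m-2)^2/(4r^2)$ outside a compact set, where it is thus stable by Hardy's inequality. Farina \cite{F} proved that an entire solution which is stable outside a compact set vanishes if $p\ne p_n$ and $p$ is below the Joseph--Lundgren exponent $1+4/(n-4-2\sqrt{n-1})$. This exponent exceeds $p_m$, so $p\to p_n$.
\end{proof}

\begin{lemma}\label{floq}
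For a simple string, the spaces of radial Bloch solutions with frequencies in $(0,\pi)$ have total dimension at most one. A nontrivial such solution has $J\ne0$.
\end{lemma}
\begin{proof}
Each space is the complexification of the real space of solutions $\psi=\psi_1+i\psi_2$ with $\psi(-t,y)=\overline{\psi(t,y)}$. Setting $\sigma=\tan(\omega/2)>0$, these satisfy
$$\partial_t\psi_1=\psi_2=0\ \text{ at }t=0,\qquad\psi_2=\sigma\psi_1,\quad\partial_t\psi_1=-\sigma\partial_t\psi_2\ \text{ at }t=\tfrac12.$$
Green's formula with $U_t$ shows first that $\psi_2\in\mathcal V$ and then that $\psi_1\in\mathcal V$.

Suppose that $\psi_2=cU_t$. Then $\psi_1+\sigma\psi_2$ has zero Cauchy data at $t=\frac12$, so it vanishes. The condition at $t=0$ and Hopf's lemma give $c=0$, that is $\psi=0$. Hence $Q(\psi_2)>0$ for $\psi\ne0$, by Lemma \ref{lim} iii).

Integrating by parts we get $J=2(\sigma+\sigma^{-1})Q(\psi_2)>0$. For two solutions $\psi,\psi'$ we get
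$$Q(\psi_1,\psi_1')=-\frac\sigma{\sigma'}\,Q(\psi_2,\psi_2').$$
Thus $Q(\psi_1)<0$ and, by symmetry, $Q(\psi_1,\psi_1')=0$ if $\sigma\ne\sigma'$. Two independent solutions would contradict Lemma \ref{lim} ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{strings}]
Let $(U,p)\in\Gamma$. Since $U_r<0$, the operator $L$ is nonnegative on the spherical harmonics of degree one in $y$, with periodic kernel spanned by the $U_{y_i}$. It is positive on those of higher degree. By the diamagnetic inequality there are no other Bloch solutions in these sectors. The odd radial ones of frequency $0$ are multiples of $U_t$, which has a sign in the half cell.

By Lemma \ref{floq}, $U$ is therefore nondegenerate unless it has an even radial Bloch solution of frequency $0$, or a radial one of frequency $\pi$. The first case occurs at the critical points of $p$ on $\Gamma$. These are isolated, because $p$ is analytic and not constant. The second case does not occur at $U_1$, where the only frequency is $0$, nor near $U_1$. By the analytic Fredholm theorem it occurs at isolated points of $\Gamma$. Finally $p:\Gamma\to(p_n,p_m)$ is proper and onto by Proposition \ref{branch}, so the image $\mathcal D_n$ of all these points has no accumulation point in the interval.
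\end{proof}

\section{Appendix}
We collect here the estimates on the approximate solution.

\begin{lemma}\label{wall}
Let $U^*$ be the reflection of $U$ in the hyperplane $y_1=-d$. The energy of one period of $U-U^*$ in $\{y_1>-d\}$ is
$$\E+c_0d^{2-m}+c_1d^{2-m-\nu}+O(d^{2-m-2\nu}),\qquad c_0>0.$$
\end{lemma}
\begin{proof}
By the equations, this energy equals $\int\frac12(U^p-U^{*p})(U-U^*)-\frac1{p+1}(U-U^*)^{p+1}$. Subtract $\E=(\frac12-\frac1{p+1})\int U^{p+1}$ and $\frac12\int_{r<d/2}U^pU^*$. The remaining integrand is homogeneous of degree $p+1$ in $(U,U^*)$. For $r<d/2$ it is $O(UU^{*p})$, with derivative $O(U^{*p})$ in $U$. As $\nu<2$, we may replace $U$ by $Ar^{2-m}$, and likewise $U^*$, with an error $O(d^{2-m-2\nu})$. By scaling, the result is a multiple of $d^{2-m-\nu}$.

In $\int_{r<d/2}U^pU^*$ we expand $U^*$ by \eqref{asy}. The first term is harmonic, so its mean on each sphere $|y|=r$ is $A(2d)^{2-m}$. The mean of the second is $A'(2d)^{2-m-\nu}(1+O(r^2/d^2))$. Using \eqref{asy} also for $\int_{r>d/2}U^p$, we obtain the statement, with $c_0=2^{1-m}A\int U^p$.
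\end{proof}

\begin{proof}[Proof of Lemma \ref{app}]
i) If $x\in\Om_k$, then $x^*\notin\Om_k$, and the triangle inequality shows that its distance from $\gamma$ is $\gtrsim r+d$. Hence $|\nabla^jW^*|\lesssim(r+d)^{2-m-j}$ for $j=0,1$. The term $\mathcal R_2$ consists of the higher order terms in the curvature and of the reflected curvature terms. The term $\mathcal R_3$ consists of three parts:
\begin{itemize}
\item the error of the cutoff, which is $O(R^{-m})$;
\item the error due to the reflection not being an isometry, which is $O(k^{-1}(r+d)^{3-m})$;
\item $g(W)-g(W^*)-g(W_0)$, which is $O(\rr^{-2-\nu}W^*)$.
\end{itemize}
Since $R^5\le k$, the stated bound follows. By Hardy's inequality, $\|\mathcal R_3\|_{H^{-1}}^2\lesssim\int d^{2-m-2\nu}dt+kR^{2-m}\lesssim N$.

ii) In the coordinates $(t,y)$, the terms of the energy of $W$ in $\R^n$ which are linear in $\gamma''$ are odd in $y$, or have a negligible integral in $t$. So this energy is $\E\int\lambda^\alpha dt+O(N)$. Now $\gamma'$ is an average of the $\tau_j$, with rapidly decaying weights of sum $1$ and integral $M$. Taylor's formula gives $\int\lambda^\alpha dt=M\sum|\tau_j|^\alpha+O(\|\kappa\|^2)$.

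The difference between the energy densities of $W_0$, extended by zero, and of $W$ is
$$O\big(\rr^{1-m}(r+d)^{1-m}+\rr^{-m-\nu}(r+d)^{2-m}\big).$$
Its integral over the part of a section where $r+d\asymp s$ is $O(s^{2-m})$. The scales $s\gtrsim R$ thus contribute $O(N)$. Let $\kappa^*_l(t)$ be the supremum of $|\gamma''|$ within distance $l$ of $t$. At a scale $s\lesssim R$, the curve, the boundary and the reflection differ in $C^1$ from those of Lemma \ref{wall} by $O(\epsilon_s)$, where
$$\epsilon_s=|d'|+|\lambda-1|+s(\kappa^*_{Cs}+1/k).$$
At the reflected points $U$ is independent of $t$, up to an exponentially small error. So the integral over the section differs from the flat one by $O(\sum_ss^{2-m}\epsilon_s)$, summed over the dyadic $s\ge d$.

Since $d\circ\gamma>0$, Taylor's formula on an interval of length $s^5$ gives $|d'|\lesssim s^{-4}+s^5(\kappa^*_{s^5}+1/k)$ where $d\le s$. Moreover $\|\kappa^*_l\|_2\lesssim\sqrt l\,\|\kappa\|$ and $|\{d\le s\}|\lesssim s^{m+2}N$. By the Cauchy--Schwarz inequality,
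\begin{equation}\label{tilt}
\sum_s\int_{\{d\le s\}}s^{2-m}\epsilon_s\,dt\lesssim\int d^{-m-2}dt+N\sum_ss^{11-m/2}\lesssim N.
\end{equation}
Hence $E(W_0)=M\sum(\E|\tau_j|^\alpha+w(d_j))+O(N)$. On the other hand
$$\ell_j=|\tau_j|\rho(d_j)+O\big(d_j^{1-m}(|d_{j+1}-d_j|+d_j^{1-m}+1/k)\big).$$
By \eqref{tilt} and the definition of $\rho$, $F_0$ has the same expansion.

iii) The same comparison reduces $\int qW^*$ to the flat case, up to $O(N)$. There the mean value property gives $A(2d)^{2-m}\int q+O(d^{2-m-\nu})$ on each period. We conclude by \eqref{Bb}.
\end{proof}

\end{document}
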